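\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cE}{{\cal E}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\Proof}{\underbar{Proof}{\hskip 0.1in}}
\newcommand{\Note}{\underbar{Note}{\hskip 0.1in}}

\title{THE PAYNE--P\'OLYA--WEINBERGER CONJECTURE FOR HIGHER EIGENVALUES IN THE PLANE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Consecutive eigenvalues $\lambda_k$, $\lambda_{k+1}$ of the Dirichlet Laplacian on a bounded planar region cannot be far apart. Payne, P\'olya and Weinberger, \cite{ppw}, proved in 1956 that $\lambda_{k+1}\leq 3\lambda_k$, and conjectured that for every $k$ the best constant is the ratio of the first two eigenvalues of a disc:
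\begin{equation}
\lambda_{k+1}\leq K\lambda_k,\qquad K=j_{1,1}^2/j_{0,1}^2=2.5387\ldots \label{ppw}
\end{equation}
Here $j_{n,i}$ is the $i$th positive zero of the Bessel function $J_n$. Ashbaugh and Benguria proved this for $k=1$, \cite{ab1}, and for $k=2,3$, \cite{ab2}. To our knowledge the cases $k\geq 4$ have remained open, \cite{ash,hen}, and no constant below $3$ has been obtained for all $k$ and all regions.

Our main result, Theorem~\ref{main}, is a proof of (\ref{ppw}) for every $k$. In Theorem~\ref{gaps} we show that the same sharp constant bounds every spectral gap of a Schr\"odinger operator with a non-negative potential on any open subset of the plane, including gaps in the essential spectrum.

Our argument has a parallel in the method by which Davies and Plum, \cite{dp}, tell true eigenvalues from spurious ones. They minimize a residual over a fixed trial space, with and without truncation, and study the minima as functions of a parameter. A similar comparison appears here in the opposite direction. A gap wider than (\ref{ppw}) allows would protect a certain family of multiplication operators from spectral pollution, while a winding number shows that pollution must occur.

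\section{Formulation of the Problem}

We identify $\R^2$ with $\C$. Let $\Omega$ be a non-empty open subset of the plane and let $0\leq V\in L^1_{\rm loc}(\Omega)$. We denote by $H$ the self-adjoint operator on $L^2(\Omega)$ associated with the closure of the form
\[
\cE(u)=\int_\Omega (|\nabla u|^2+V|u|^2),\qquad u\in C_c^\infty(\Omega).
\]
Functions are complex-valued and are extended by zero outside $\Omega$. The domain $\Dom(\cE)$ lies in $W^{1,2}(\R^2)$ and is invariant under multiplication by bounded Lipschitz functions. The operator $H$ commutes with complex conjugation. We put
\[
\alpha=j_{0,1}^2,\qquad \beta=j_{1,1}^2=K\alpha .
\]
By a dilation we may always place the lower end of the interval under study at $\alpha$.

Earlier work on (\ref{ppw}) is of two kinds. Commutator methods multiply each of the first $k$ eigenfunctions by a coordinate, remove the components along those eigenfunctions, and add the resulting inequalities. They apply to all $k$, and were developed by Hile and Protter, \cite{hp}, Yang, \cite{yang}, and Harrell and Stubbe, \cite{hs1}. Periodic operators are treated in \cite{hs2}, and more recent bounds on gaps and ratios may be found in \cite{czy,fun}. When $\lambda_1,\ldots,\lambda_k$ are nearly equal, however, the commutator inequalities return the constant $3$. Isoperimetric methods, \cite{ab1}, use a multiplier modelled on the disc and give the sharp constant. Their difficulty is that the centre of the multiplier supplies only enough parameters for orthogonality to one eigenfunction.

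Given a bounded self-adjoint operator $M$ and the orthogonal projection $P$ onto a trial space $\cL$, Davies and Plum, following \cite{dav}, consider the minima of $\|(M-\lambda)u\|$ and $\|P(M-\lambda)u\|$ over unit vectors $u\in\cL$. The second vanishes at every eigenvalue of the truncation $PMP$, and they reject such an eigenvalue if the first is not small. We replace $M-\lambda$ by the operator of multiplication by
\[
G_c(x)=G(x-c),\qquad c\in\C .
\]
For the moment $G$ is any bounded Lipschitz function which vanishes only at $0$ and equals $x/|x|$ for $|x|\geq 1$. The two residual functions are
\begin{align*}
F_{\cL}(c)&=\inf\{\|G_cu\|:u\in\cL,\ \|u\|=1\},\\
F^0_{\cL}(c)&=\inf\{\|PG_cu\|:u\in\cL,\ \|u\|=1\},
\end{align*}
and we write $A_c$ for $PG_cP$ restricted to $\cL$. Our aim is to rule out the following hypothesis.

\medskip
{\it (G) The spectral projection $P$ of $H$ for $[0,\alpha]$ is non-zero, and $\Spec(H)$ does not meet $(\alpha,\nu)$ for some $\nu>\beta$.}

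\begin{lemma}\label{nopoll}
Assume (G), let $\cL$ be the range of $P$, and suppose that
\begin{equation}
\cE(G_cu)\leq\beta\|G_cu\|^2\label{R}
\end{equation}
for all $u\in\cL$. Then $F^0_{\cL}(c)\geq(1-\beta/\nu)^{1/2}F_{\cL}(c)$.
\end{lemma}

\Proof If $\psi=G_cu$ then $\nu(\|\psi\|^2-\|P\psi\|^2)\leq\cE(\psi)\leq\beta\|\psi\|^2$.

\section{Inevitability of Pollution}

In finite dimensions $F_{\cL}$ is positive everywhere. The next lemma shows that $F^0_{\cL}$ is not. The unknowns are the centre and the trial function together, and this is what allows $k$ orthogonality conditions to be met.

\begin{lemma}\label{degree}
If $\cL$ has finite dimension $k\geq1$, then there exist $c\in\C$ and a non-zero $u\in\cL$ such that $G_cu$ is orthogonal to $\cL$.
\end{lemma}

\Proof The matrix $A_c$ depends continuously on $c$. For each $x$ we have $G_c(x)+c/|c|\to0$ as $|c|\to\infty$, so $\|A_c+(c/|c|)I\|\to0$ by dominated convergence. On a large circle $A_c$ is therefore homotopic to $-(c/|c|)I$ through invertible matrices, and $\det A_c$ has winding number $k$. Hence $\det A_c$ vanishes inside the circle.

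\medskip
For $k=1$ this is Weinberger's centre of mass argument, \cite{wei}. Truncations of multiplication by $x/|x|$ are familiar from the quantum Hall effect, \cite{ass}, and topologically forced zeros of truncated position operators appear in the work of Loring, \cite{lor}.

The price of Lemma~\ref{degree} is that $u$ is neither real nor an eigenfunction. We must therefore prove (\ref{R}) on the whole of the complex space $\cL$.

\section{Choice of the Multiplier}

We use the multiplier of \cite{ab1}. Let $\phi(r)=J_0(j_{0,1}r)$ and put
\[
g(r)=C_0\,J_1(j_{1,1}r)/\phi(r)\quad(0\leq r\leq1),\qquad g(r)=1\quad(r>1).
\]
The singularity at $r=1$ is removable, and $C_0$ is chosen so that $g(1)=1$. From now on $G(r\rme^{i\theta})=g(r)\rme^{i\theta}$. We write
\[
s=r^2,\qquad p=1-g^2,\qquad T=2g^2/s,
\]
and, for $0<r<1$,
\[
y=rg'/g,\qquad z=-r\phi'/\phi .
\]
Bessel's equation gives
\begin{equation}
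g''+\frac{g'}{r}=\frac{2yz+1}{s}\,g-(\beta-\alpha)g,\qquad rz'=z^2+\alpha s\label{ode}
\end{equation}
on $(0,1)$. The only numerical information needed is
\[
5.783<\alpha<5.784,\qquad 14.681<\beta<14.682,\qquad j_{0,2}>5.52 .
\]
The other properties of Bessel functions used below may be found in \cite[Ch.~15]{wat}. As in \cite{ab1}, we obtain estimates from their product expansions.

\begin{lemma}\label{bessel}
We have $g'(1)=0$, and for $0<r<1$
\begin{gather}
(1-s)(1+s/5)\leq y\leq1,\label{y}\\
z\geq\frac{2s}{1-s}+\Big(\frac\alpha2-2\Big)s,\label{z}\\
(1-s)^2/2\leq p\leq1-s.\label{p}
\end{gather}
\end{lemma}

\Proof At $r=1$ the function $z$ has a pole, while $g$ extends analytically from the left. So (\ref{ode}) forces $y(1)=0$.

Put $\xi_i=j_{0,i}^2/\alpha$ and $\eta_i=j_{1,i}^2/\beta$. Then $\xi_1=\eta_1=1$ and
\[
\phi=\prod_{i\geq1}(1-s/\xi_i),\qquad g={\rm const}\cdot r\prod_{i\geq2}\frac{1-s/\eta_i}{1-s/\xi_i}.
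\]
Rayleigh's formulae state that $\sum\xi_i^{-1}=\alpha/4$ and $\sum\eta_i^{-1}=\beta/8$. Since $z=\sum 2s/(\xi_i-s)$, we obtain (\ref{z}) by replacing $\xi_i-s$ with $\xi_i$ for $i\geq2$.

The zeros of $J_0$ and $J_1$ interlace, and consecutive zeros of $J_0$ differ by less than $\pi$. For $i\geq2$ it follows that
\[
j_{1,i}<j_{0,i+1}<j_{0,i}+\pi<1.57\,j_{0,i}.
\]
As $1.57^2<K$, this gives $1<\eta_i<\xi_i$. Therefore
\[
1-y=\sum_{n\geq1}\gamma_ns^n,\qquad \gamma_n=2\sum_{i\geq2}(\eta_i^{-n}-\xi_i^{-n})>0
\]
for $0\leq s\leq1$. Here $\sum\gamma_n=1$ because $y(1)=0$, and $\gamma_1=\beta/4-\alpha/2<4/5$. Hence $0\leq1-y\leq4s/5+s^2/5$, which is (\ref{y}).

Finally the derivative of $\log g^2$ with respect to $s$ is $y/s$, which lies between $1/s-1$ and $1/s$. Integrating from $s$ to $1$ gives $s\leq g^2\leq s\rme^{1-s}$. We deduce (\ref{p}) from the inequality $(1-\tau)\rme^\tau\leq1-\tau^2/2$, with $\tau=1-s$.

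\medskip
The lemma implies that $|G|\leq1$. It also shows that $\nabla G$ is Lipschitz, and that for some constant $C$
\begin{equation}
|\nabla G(x)|+|\Delta G(x)|\leq C(1+|x|)^{-1}\label{decay}
\end{equation}
almost everywhere.

\section{Bounding the Eigenvalues}

The calculations which follow take place in the whole plane and do not involve $\Omega$. Let
\[
Q_\lambda(u)=\int_{\R^2}(|\nabla u|^2-\lambda|u|^2).
\]
If $f\in C_c^\infty(\R^2)$ is real then $|\nabla(Gf)|^2=|\nabla(gf)|^2+g^2f^2/s$. Moreover
\[
\int|\nabla(gf)|^2=\int(g^2|\nabla f|^2-f^2g\Delta g),
\]
with no contribution from the unit circle because $g'(1)=0$. Using (\ref{ode}) we find that
\begin{equation}
D(f):=Q_\alpha(f)-Q_\beta(Gf)=\int_{\R^2}(p|\nabla f|^2+Uf^2),\label{D}
\end{equation}
where $U$ is the bounded radial function
\[
U=\begin{cases}Tyz-\alpha p&\text{if }r<1,\\ \beta-\alpha-1/s&\text{if }r>1.\end{cases}
\]
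In particular $U>7.89$ for $r>1$. On the $m$th angular Fourier mode, $D$ and $Q_\alpha$ reduce to $2\pi$ times the forms
\begin{align*}
D_m(f)&=\int_0^\infty\{p|f'|^2+(U+m^2p/s)|f|^2\}\,r\rmd r,\\
E_m(f)&=\int_0^\infty\{|f'|^2+(m^2/s-\alpha)|f|^2\}\,r\rmd r .
\end{align*}

\begin{lemma}\label{radial}
Let $f(r)$ be the $m$th Fourier coefficient of a function in $C_c^\infty(\R^2)$. If $m=0$ then
\begin{align}
D_0(f)&\geq\int_1^\infty U|f|^2r\rmd r,\label{D0}\\
E_0(f)&\geq-\alpha\int_1^\infty|f|^2r\rmd r\qquad\text{provided }f(1)=0.\label{E0}
\end{align}
If $m\neq0$ and $\mu=m^2-1$ then
\begin{align}
D_m(f)&\geq\int_0^1\{(1+s^2)T+\mu p/s\}|f|^2r\rmd r+\int_1^\infty U|f|^2r\rmd r,\label{Dm}\\
E_m(f)&\geq\int_0^\infty(\mu/s)|f|^2r\rmd r-\alpha\int_1^\infty|f|^2r\rmd r.\label{Em}
\end{align}
\end{lemma}

\Proof The bound (\ref{E0}) holds because $\alpha$ is the first Dirichlet eigenvalue of the unit disc. For the others we use Jacobi's device of completing a square. If $q\geq0$, and $q\sigma|f|^2$ vanishes at both ends of an interval, then expanding $\int q|f'-\sigma f/r|^2r\rmd r\geq0$ and integrating by parts gives
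\begin{equation}
\int q|f'|^2r\rmd r\geq-\int\frac{r(q\sigma)'+q\sigma^2}{s}\,|f|^2r\rmd r.\label{jac}
\end{equation}
We note that $rp'=-sTy$ on $(0,1)$, and that $p$ has a double zero at $r=1$.

Take $q=p$ and $\sigma=-z$ on $(0,1)$. By (\ref{ode}) the fraction in (\ref{jac}) equals $Tyz-\alpha p=U$, and this proves (\ref{D0}).

Now let $m\neq0$, so that $f(0)=0$. Put $\chi(r)=J_1(j_{0,1}r)$ for $r\leq1$ and $\chi(r)=J_1(j_{0,1})/r$ for $r>1$. This function is positive for $r>0$, and it is $C^1$ because $tJ_1'(t)=tJ_0(t)-J_1(t)$. If $\sigma=r\chi'/\chi$ then $r\sigma'+\sigma^2$ equals $1-\alpha s$ for $r<1$ and $1$ for $r>1$. So (\ref{jac}) on $(0,\infty)$, with $q=1$, yields (\ref{Em}).

Finally take $q=p$ and $\sigma=1-\kappa s$ on $(0,1)$, where $\kappa=\alpha/2-1$. We obtain (\ref{Dm}) with $(1+s^2)T$ replaced by
\[
W=Ty(z+1-\kappa s)+p(\alpha-4-\kappa^2s).
\]
By (\ref{z}) we have $z+1-\kappa s\geq(1+s^2)/(1-s)$. By (\ref{p}) we have $g^2\geq s$, so $0\leq p/T\leq(1-s)/2$. Since $\alpha-4>1.78$ and $\kappa^2<3.6$, it follows from (\ref{y}) that
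\[
W/T\geq1+s^2+\tfrac15s(1+s^2)-\tfrac12(1-s)(3.6s-1.78)_+ .
\]
The last term vanishes for $s\leq0.49$. For $s\geq0.49$ its size is at most $1.82^2/28.8<0.12$, whereas $s(1+s^2)/5>0.12$. Hence $W\geq(1+s^2)T$.

\medskip
It follows that $Q_\beta(Gu)\leq Q_\alpha(u)$ for real $u$. This inequality is false for complex $u$, as one sees by taking $u=f(r)\rme^{im\theta}$ with $f$ supported in $r>1$ and $m$ large. The remedy is to give the real and imaginary parts different weights.

\begin{lemma}\label{form}
Let $u=a+ib$, where $a,b\in W^{1,2}(\R^2)$ are real and $b$ has mean value zero on the unit circle. Then
\[
Q_\beta(Gu)\leq Q_\alpha(a)+\frac94Q_\alpha(b)-\frac1{10}\int_{|x|>1}|u|^2 .
\]
\end{lemma}

\Proof Both sides, and the mean value of $b$, are continuous in the $W^{1,2}$ norm. We may therefore assume that $a,b\in C_c^\infty(\R^2)$. In polar coordinates one finds that $Q_\beta(Gu)=Q_\beta(Ga)+Q_\beta(Gb)+J$, where
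\[
J=\int_{\R^2}T(a\,\partial_\theta b-b\,\partial_\theta a)=2\int_{\R^2}Ta\,\partial_\theta b .
\]
By (\ref{D}) the assertion is equivalent to
\[
D(a)+D(b)+\frac54Q_\alpha(b)-J\geq\frac1{10}\int_{|x|>1}|u|^2 .
\]
Write $a=\sum a_m(r)\rme^{im\theta}$ and $b=\sum b_m(r)\rme^{im\theta}$, so that $b_0(1)=0$. It suffices to prove that for every $m\in\Z$
\begin{multline}
D_m(a_m)+D_m(b_m)+\frac54E_m(b_m)-\frac1{10}\int_1^\infty(|a_m|^2+|b_m|^2)r\rmd r\\
\geq2|m|\int_0^\infty T|a_mb_m|\,r\rmd r.\label{mode}
\end{multline}
For $m=0$ this follows from (\ref{D0}) and (\ref{E0}), because $5\alpha/4<7.23$.

For $m\neq0$, Lemma~\ref{radial} bounds the left side of (\ref{mode}) below by an integral $\int_0^\infty(\Phi|a_m|^2+\Psi|b_m|^2)r\rmd r$ with positive $\Phi$ and $\Psi$. We need only check that $\Phi\Psi\geq m^2T^2=(1+\mu)T^2$ pointwise.

If $r>1$ then $T=2/s$, $\Phi>7.79$ and $\Psi>0.56+5\mu/(4s)$. Hence
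\[
\Phi\Psi>4+4\mu/s\geq(1+\mu)T^2 .
\]
If $r<1$ then $\Phi=(1+s^2)T+\mu p/s$ and $\Psi=\Phi+5\mu/(4s)$. Hence
\[
\Phi\Psi\geq T^2+\mu\,\frac Ts\,(1+s^2)\Big(2p+\frac54\Big).
\]
Since $sT=2-2p$, it remains to show that $(1+s^2)(2p+5/4)\geq2-2p$. With $\tau=1-s$ we have $2p\geq\tau^2$ by (\ref{p}), and
\[
4\{(1+s^2)(\tau^2+5/4)-(2-\tau^2)\}=4\tau^2(1-\tau)^2+(13\tau^2-10\tau+2).
\]
The last quadratic has negative discriminant, so the right side is positive.

\medskip
We can now return to $H$ and establish (\ref{R}).

\begin{lemma}\label{resid}
Let $\cL\subseteq\Dom(\cE)$ be a complex linear subspace which is invariant under complex conjugation, and on which $\cE(u)\leq\alpha\|u\|^2$. Then for all $c\in\C$ and $u\in\cL$
\[
\cE(G_cu)\leq\beta\|G_cu\|^2-\frac1{10}\int_{|x-c|>1}|u|^2 .
\]
\end{lemma}

\Proof We translate so that $c=0$. Multiplying $u$ by a constant of modulus $1$ changes neither side, so we may assume that its mean value on the unit circle is real. Its real and imaginary parts $a,b$ then satisfy the conditions of Lemma~\ref{form}. Since $V\geq0$ and $|G|\leq1$, we have $\int V|Gu|^2\leq\int Va^2+\frac94\int Vb^2$. Adding this to the inequality of Lemma~\ref{form} gives
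\[
\cE(Gu)-\beta\|Gu\|^2+\frac1{10}\int_{|x|>1}|u|^2\leq\{\cE(a)-\alpha\|a\|^2\}+\frac94\{\cE(b)-\alpha\|b\|^2\}.
\]
The right side is non-positive because $a$ and $b$ both lie in $\cL$.

\begin{theorem}\label{main}
Let $\Omega\subset\R^2$ be bounded and open, let $V\geq0$, and let $\lambda_1\leq\lambda_2\leq\ldots$ be the eigenvalues of $H$, repeated according to multiplicity. Then
\[
\lambda_{k+1}\leq K\lambda_k
\]
for all $k\geq1$. If $V=0$ and $\Omega$ is connected, then equality holds only when $k=1$ and $\Omega$ is a disc, up to a set of zero capacity.
\end{theorem}

\Proof After a dilation we have $\lambda_k=\alpha$. Let $\cL$ be the complex linear span of real orthonormal eigenfunctions associated with $\lambda_1,\ldots,\lambda_k$. Choose $c$ and $u$ by Lemma~\ref{degree}. The function $\psi=G_cu$ is non-zero and orthogonal to $\cL$, so Lemma~\ref{resid} gives
\[
\lambda_{k+1}\|\psi\|^2\leq\cE(\psi)\leq\beta\|\psi\|^2-\frac1{10}\int_{|x-c|>1}|u|^2 .
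\]
Hence $\lambda_{k+1}\leq\beta=K\lambda_k$.

If equality holds then $u$ vanishes outside the unit disc $B$ with centre $c$. When $V=0$ the function $u$ is real analytic in $\Omega$, so a connected $\Omega$ must be contained in $B$. Then $\lambda_1\geq\alpha=\lambda_k$, and $k=1$ because $\lambda_1$ is simple. Moreover $u\in W_0^{1,2}(\Omega)$ is a ground state of $B$. It has no zeros in $B$, so $B\setminus\Omega$ has zero capacity.

\section{Gaps in the Essential Spectrum}

We now allow $\Omega$ to be unbounded. One cannot simply apply Theorem~\ref{main} to large bounded parts of $\Omega$, because the eigenvalues which it places in a gap might be spurious ones created by the new boundary. We work instead with the residual functions of the infinite-dimensional spectral subspace, and replace the determinant in Lemma~\ref{degree} by a localized trace.

In the next three lemmas we assume (G), and $\cL$ is the range of $P$. This space satisfies the conditions of Lemma~\ref{resid}. The letter $C$ denotes constants which may depend on $H$, but not on $c$ or on the large parameter $L$ introduced below.

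The heat kernel of $H$ is dominated by that of the plane, \cite{heat}. Writing $u=\rme^{-H}\rme^Hu$, we obtain
\begin{equation}
\|u\|_\infty\leq C\|u\|\qquad(u\in\cL).\label{sup}
\end{equation}

\begin{lemma}\label{inv}
The operators $A_c$ are invertible on $\cL$, and $\|A_c^{-1}\|\leq C$.
\end{lemma}

\Proof By (\ref{sup}) there exists $r_0\in(0,1)$ such that no disc of radius $r_0$ carries more than half of $\|u\|^2$, for any $u\in\cL$. Since $g(r)\geq r_0$ for $r\geq r_0$, we have $F_{\cL}(c)\geq r_0/\sqrt2$. Lemmas~\ref{nopoll} and \ref{resid} now give a positive lower bound on $F^0_{\cL}(c)$, independent of $c$. The same bound applies to the adjoint, because $\|A_c^*u\|=\|A_c\bar u\|$.

\medskip
Let $w(x)=(1-|x|/L)_+$, and define operators on $\cL$ by
\[
Y=PwP,\qquad Z=(I-P)wP .
\]
We write $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm and put $n=\|wP\|_\HS$. The next estimate is a sum rule of the kind used in \cite{ppw,hs2}.

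\begin{lemma}\label{cut}
There are arbitrarily large $L$ for which $0<n<\infty$ and $\|Z\|_\HS\leq Cn/L$.
\end{lemma}

\Proof Let $\{u_j\}$ be an orthonormal basis of $\cL$. By (\ref{sup}) the function $\sum|u_j|^2$ is bounded, so its integral $N(L)$ over $|x|<L$ is $O(L^2)$. As $P\neq0$, there are arbitrarily large $L$ with $0<N(L)\leq5N(L/2)$. For these $L$ we have $N(L)/20\leq n^2\leq N(L)$.

For $u\in\cL$ we have the two identities
\begin{align*}
\cE(wu)&={\rm Re}\,\langle Hu,(Y^2+Z^*Z)u\rangle+\int|\nabla w|^2|u|^2,\\
\cE(wu)&=\langle HYu,Yu\rangle+\cE(Zu).
\end{align*}
We put $u=u_j$ and sum over $j$. Since $H$ is bounded on $\cL$, the terms involving $Y$ have the same finite trace and cancel. Now $\cE(Zu_j)\geq\nu\|Zu_j\|^2$, while $\tr(Z^*ZH)\leq\alpha\|Z\|_\HS^2$. Therefore
\[
(\nu-\alpha)\|Z\|_\HS^2\leq N(L)/L^2\leq20n^2/L^2 .
\]

\medskip
We take $L\geq4$ as in Lemma~\ref{cut} and put $R=L^{3/2}$ and $\ell=(\log R)^{1/2}$. For a family of operators $S_c$ we define
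\[
\|S_c\|_R=\Big(\int_{|c|<R}\|S_c\|_\HS^2\rmd^2c\Big)^{1/2}.
\]
If $c=c_1+ic_2$ we write $\partial_j=\partial/\partial c_j$ and $X_j=A_c^{-1}\partial_jA_c$.

\begin{lemma}\label{comm}
For $j=1,2$ we have
\[
\|[Y,X_j]\|_R\leq C\ell n/L,\qquad\|X_jY\|_R+\|YX_j\|_R\leq C\ell n .
\]
\end{lemma}

\Proof Let $h_c(x)=(1+|x-c|)^{-1}$. The integral of $h_c(x)^2$ over $|c|<R$ is at most $C\ell^2$ for every $x$. Hence
\begin{equation}
\int_{|c|<R}\|h_cf\|^2\rmd^2c\leq C\ell^2\|f\|^2\label{sq}
\end{equation}
for all $f\in L^2(\Omega)$. By (\ref{decay}) it follows that $\|(\partial_jG_c)S\|_R\leq C\ell\|S\|_\HS$ for any fixed Hilbert--Schmidt operator $S$. In particular $\|X_jY\|_R\leq C\ell n$.

Next let $f\perp\cL$ and $v\in\cL$, and put $f_t=\rme^{-tH}f$ and $v_t=\rme^{tH}v$. Then $\|f_t\|\leq\rme^{-\nu t}\|f\|$ and $\|v_t\|+\|\nabla v_t\|\leq C\rme^{\alpha t}\|v\|$. For $t>0$
\[
\frac{\rm d}{{\rm d}t}\langle G_cf_t,v_t\rangle=\cE(G_cf_t,v_t)-\cE(f_t,\overline{G_c}v_t)=\int f_t\,(2\nabla G_c\cdot\nabla\bar v_t+\bar v_t\Delta G_c).
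\]
Integrating over $t$ and using (\ref{decay}), we obtain
\[
\|PG_cf\|\leq C\int_0^\infty\rme^{\alpha t}\|h_cf_t\|\rmd t .
\]
By Minkowski's inequality and (\ref{sq}), the left side has norm at most $C\ell\|f\|$ in $L^2(|c|<R)$. Applying this to each $f=Zu_i$ gives $\|PG_cZ\|_R\leq C\ell\|Z\|_\HS$. The same argument applies to $\overline{G_c}$.

For any bounded function $\zeta$ one has
\[
[Y,P\zeta P]=P\zeta Z-(P\bar\zeta Z)^* .
\]
Taking $\zeta=G_c$ and $\zeta=\partial_jG_c$, we conclude from Lemma~\ref{cut} that
\[
\|[Y,A_c]\|_R+\|[Y,\partial_jA_c]\|_R\leq C\ell n/L .
\]
The first assertion follows from this, Lemma~\ref{inv} and the identity
\[
[Y,X_j]=A_c^{-1}[Y,\partial_jA_c]-A_c^{-1}[Y,A_c]X_j .
\]
The remaining bound follows by writing $YX_j=X_jY+[Y,X_j]$.

\begin{theorem}\label{gaps}
Let $\Omega$ be any non-empty open subset of $\R^2$ and let $V\geq0$. If $\lambda>0$ and $\lambda\geq\min\Spec(H)$ then
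\[
\Spec(H)\cap(\lambda,K\lambda]\neq\emptyset .
\]
\end{theorem}

\Proof We may assume that $\lambda=\alpha$. If the assertion fails then (G) holds, because the spectrum is closed. Consider
\[
\omega=\int_{|c|=R}\{\tr(Y^2X_1)\rmd c_1+\tr(Y^2X_2)\rmd c_2\}.
\]
We have $\partial_1X_2-\partial_2X_1=-[X_1,X_2]$ when $A_c$ is a $C^2$ family, so Stokes' theorem gives
\[
\omega=-\int_{|c|<R}\tr(Y^2[X_1,X_2])\rmd^2c .
\]
This formula extends to our $C^1$ family by mollifying $G$. Now
\[
\tr(Y^2[X_1,X_2])=\tr\{[Y,X_1](X_2Y+YX_2)\},
\]
so Lemma~\ref{comm} implies that
\begin{equation}
|\omega|\leq Cn^2L^{-1}\log L.\label{small}
\end{equation}

We next evaluate $\omega$ directly. Put $c=R\rme^{it}$ and $\zeta_t=\partial_tG_c-iG_c$. Then
\[
\omega=2\pi i\|Y\|_\HS^2+\int_0^{2\pi}\tr(YA_c^{-1}P\zeta_tY)\rmd t .
\]
On the support of $w$ we have $G_c(x)=(x-c)/|x-c|$, and therefore
\[
|\zeta_t(x)|=\Big|{\rm Re}\,\frac{x}{c-x}\Big|\leq2L/R .
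\]
For arbitrary $x$ we have $|\zeta_t(x)|\leq1+CRh_c(x)$, whence $\int_0^{2\pi}|\zeta_t(x)|^2\rmd t\leq CR$. Since $Y=wP-Z$, these two bounds give
\[
\int_0^{2\pi}\|\zeta_tY\|_\HS\rmd t\leq CnL/R+CR^{1/2}\|Z\|_\HS\leq CnL^{-1/4}.
\]
Moreover $\|Y\|_\HS^2=n^2-\|Z\|_\HS^2$. It follows that $\omega/n^2\to2\pi i$ as $L\to\infty$ through the values provided by Lemma~\ref{cut}. This contradicts (\ref{small}).

\medskip
\Note The theorem is a prior bound on the function $F(\lambda)={\rm dist}(\lambda,\Spec(H))$ which the method of \cite{dp} approximates. For all $\lambda\geq\min\Spec(H)$ it gives
\[
F(\lambda)\leq\frac{K-1}{K+1}\,\lambda\leq0.435\,\lambda .
\]

\section{The Ashbaugh--Benguria Papers}

For $k=1$ our trial function is the one used in \cite{ab1}. There its Rayleigh quotient is estimated by rearrangement and by Chiti's comparison theorem, both applied to a positive eigenfunction. The cases $k=2,3$ are deduced in \cite{ab2} from the bound $\lambda_4\leq K\lambda_2$, which uses the nodal domains of the second eigenfunction. We have replaced these steps by Lemma~\ref{form}. It is an inequality between quadratic forms, and so applies to arbitrary combinations of eigenfunctions.

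The results of \cite{ab1,ab2} hold in all dimensions, whereas ours are confined to the plane, the setting of the original conjecture. We have not proved the analogue of (\ref{ppw}) for $k\geq4$ in dimension three or more. Nor have we proved the stronger conjecture $\lambda_{2k}\leq K\lambda_k$ of Ashbaugh and Benguria; see \cite{ash}.

\section{Three Examples}

If $\Omega$ is the union of $k$ unit discs with disjoint closures, and $V=0$, then $\lambda_k=\alpha$ and $\lambda_{k+1}=\beta$. Join the discs by straight corridors of width $\varepsilon$ to make a connected region. As $\varepsilon\to0$ the form domains decrease to that of the union of the discs, and the eigenvalues converge. The constant in Theorem~\ref{main} is therefore optimal for each $k$, even among connected regions.

Next let $\Omega=\R^2$. Let $V$ vanish on the unit discs centred at the points of $3\Z^2$, and equal a constant $h>0$ elsewhere. The $j$th spectral band lies between the $j$th Neumann and Dirichlet eigenvalues of the period square centred at $0$. As $h\to\infty$ both converge to the $j$th Dirichlet eigenvalue of the unit disc, by monotone convergence of forms. The first gap thus converges to $(\alpha,\beta)$, so $K$ is also optimal for periodic Schr\"odinger operators.

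Finally, the Landau Hamiltonian with constant magnetic field $B>0$ has spectrum $\{B,3B,5B,\ldots\}$. Its first gap has ratio $3$, so Theorem~\ref{gaps} fails for magnetic operators. The spectral subspaces of this operator are not invariant under complex conjugation, which is the property that allowed us to treat $a$ and $b$ separately in Lemma~\ref{resid}.

\begin{thebibliography}{99}

\bibitem{ash} M.S. Ashbaugh, Open problems on eigenvalues of the Laplacian, in: Analytic and Geometric Inequalities and Applications, Kluwer, 1999, 13--28.

\bibitem{ab1} M.S. Ashbaugh and R.D. Benguria, A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions, Ann. of Math. 135 (1992) 601--628.

\bibitem{ab2} M.S. Ashbaugh and R.D. Benguria, Isoperimetric bounds for higher eigenvalue ratios for the $n$-dimensional fixed membrane problem, Proc. Roy. Soc. Edinburgh Sect. A 123 (1993) 977--985.

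\bibitem{ass} J.E. Avron, R. Seiler and B. Simon, Charge deficiency, charge transport and comparison of dimensions, Comm. Math. Phys. 159 (1994) 399--422.

\bibitem{czy} D. Chen, T. Zheng and H. Yang, Estimates of the gaps between consecutive eigenvalues of Laplacian, Pacific J. Math. 282 (2016) 293--311.

\bibitem{heat} E.B. Davies, Heat Kernels and Spectral Theory, Cambridge Univ. Press, 1989.

\bibitem{dav} E.B. Davies, Spectral enclosures and complex resonances for general self-adjoint operators, LMS J. Comput. Math. 1 (1998) 42--74.

\bibitem{dp} E.B. Davies and M. Plum, Spectral pollution, IMA J. Numer. Anal. 24 (2004) 417--438.

\bibitem{fun} K. Funano, Some universal inequalities for Dirichlet eigenvalues of the Laplacian on a Euclidean convex domain, arXiv:2604.11114.

\bibitem{hs1} E.M. Harrell and J. Stubbe, On trace identities and universal eigenvalue estimates for some partial differential operators, Trans. Amer. Math. Soc. 349 (1997) 1797--1809.

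\bibitem{hs2} E.M. Harrell and J. Stubbe, Trace identities for commutators, with applications to the distribution of eigenvalues, Trans. Amer. Math. Soc. 363 (2011) 6385--6405.

\bibitem{hen} A. Henrot, Extremum Problems for Eigenvalues of Elliptic Operators, Birkh\"auser, 2006.

\bibitem{hp} G.N. Hile and M.H. Protter, Inequalities for eigenvalues of the Laplacian, Indiana Univ. Math. J. 29 (1980) 523--538.

\bibitem{lor} T.A. Loring, K-theory and pseudospectra for topological insulators, Ann. Physics 356 (2015) 383--416.

\bibitem{ppw} L.E. Payne, G. P\'olya and H.F. Weinberger, On the ratio of consecutive eigenvalues, J. Math. and Phys. 35 (1956) 289--298.

\bibitem{wat} G.N. Watson, A Treatise on the Theory of Bessel Functions, 2nd ed., Cambridge Univ. Press, 1944.

\bibitem{wei} H.F. Weinberger, An isoperimetric inequality for the $N$-dimensional free membrane problem, J. Rational Mech. Anal. 5 (1956) 633--636.

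\bibitem{yang} H.C. Yang, An estimate of the difference between consecutive eigenvalues, ICTP preprint IC/91/60, Trieste, 1991.

\end{thebibliography}

\end{document}
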